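\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{corr}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\can}{\mathrm{can}}
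\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\LK}{L_{K(1)}}

\titleformat{\subsubsection}[runin]{\itshape}{\thesubsubsection}{5pt}{}[\ --]
\renewcommand{\thesubsubsection}{(\alph{subsubsection})}

\title{\bfseries Computing $\SK_1$ over three-dimensional local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the reduced Whitehead group of every central simple algebra $A$ over a three-dimensional local field. It is cyclic of order $\ind(A)/\per(A)$. There is no condition on the characteristic or on the ramification.

We also prove that Suslin's invariant, in the version of Kahn and Levine, is an isomorphism from this group onto the group of degree 4 classes killed by the Severi--Brauer variety of $A$. To treat wild ramification, we establish a Lichtenbaum--Quillen bound for the topological cyclic homology of maximal orders with imperfect residue field.
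\end{abstract}

\section{Introduction} \label{sec:intro}

Let $A$ be a central simple algebra over a field $F$. Its \textit{reduced Whitehead group} $\SK_1(A)$ is the kernel of the reduced norm $K_1(A)\to F^\times$. Nakayama and Matsushima proved that this group is trivial over a local field \cite{NM}. It is also trivial over a two-dimensional local field (see \cite{Mats}). In dimension three this stops: Platonov's counterexamples to the Tannaka--Artin problem live over fields such as $\Qb_p((t_1))((t_2))$ \cite{Pla}. They are tensor products of two cyclic algebras of degree $n$, and their $\SK_1$ is $\Zb/n$.

To explain these examples, Suslin proposed to map $\SK_1(A)$ to Galois cohomology of degree 4 \cite{Sus2}. Such maps were constructed by Suslin \cite{Sus2,Sus3}, Rost \cite{Mer}, Kahn--Levine \cite{KL}, and Kahn \cite{Kah}. We use the one of Kahn and Levine, denoted $\sigma_A$. If $X$ is the Severi--Brauer variety of $A$, it gives a complex
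\begin{equation} \label{eq:suslin}
0\to \SK_1(A)\xrightarrow{\ \sigma_A\ } \frac{H^4(F,\Qb/\Zb(3))}{[A]\cdot K_2(F)}\to H^4(F(X),\Qb/\Zb(3)).
\end{equation}
One would like to know when a sequence of this shape is exact, since Galois cohomology then computes $\SK_1(A)$. The model is Rost's theorem for biquaternion algebras \cite{Mer,Sus3}. Wouters compared several of the invariants, also in wild characteristic, and tested them on Platonov's algebras \cite{Wou}. Recently Baek and Merkurjev proved that $\SK_1(A)$ is non-trivial over some extension of $F$ as soon as $\ind(A)$ is not square-free \cite{BM}.

We give a complete answer over three-dimensional local fields.

\begin{thm} \label{thm:main}
Let $F$ be a three-dimensional local field and let $A$ be any central simple $F$-algebra. Then \eqref{eq:suslin} is exact, and
\[ \SK_1(A)\cong \Zb\Big/\frac{\ind(A)}{\per(A)}\Zb. \]
\end{thm}

For tame algebras over a henselian field, the work of Platonov, Draxl, Ershov, and Hazrat--Wadsworth expresses $\SK_1$ through the residue algebra and the value group \cite{Pla,Dra,Ers,HW}. In particular, the quotient $\ind/\per$ is known to give the order of $\SK_1$ for tame totally ramified algebras if there are enough roots of unity. These methods do not apply to wildly ramified algebras.

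Our proof compares the $K$-theory of a division algebra with its \'etale $K$-theory. Over local fields, the $K$-groups of division algebras were studied by Suslin--Yufryakov \cite{SY} and, with topological cyclic homology, by Hesselholt--Larsen--Lindenstrauss \cite{HLL}. The closest work to ours is Matsukawa's \cite{Mats}. He uses the \'etale comparison and relative topological cyclic homology to study reduced norms, in particular on $K_2$ over two- and three-dimensional local fields.

In Section \ref{sec:recall} we recall the invariant and the facts we need on higher local fields. Section \ref{sec:tc} contains the main new ingredient, Theorem \ref{thm:tc}. It says that wild ramification contributes to the failure of \'etale descent in low degrees only. In Section \ref{sec:residue} we deduce a residue sequence. We apply it three times in Section \ref{sec:comp} to prove Theorem \ref{thm:main}.

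Completeness is essential to the method. We do not settle Suslin's conjecture that $\SK_1$ vanishes over all fields of cohomological dimension 3. Nor do we prove that $\sigma_A$ coincides with the invariant of \cite{Sus3}; see however Corollary \ref{cor:multiples}.

\subsubsection*{Notations}
The following conventions hold everywhere.
\begin{itemize}
\item We fix a prime $p$ and put $H^{q+1}(F)=H^{q+1}(F,\Qb_p/\Zb_p(q))$. In characteristic $p$ this is Kato's group, defined by logarithmic de Rham--Witt forms. A separable closure of $F$ is denoted $F_s$.
\item A \textit{division algebra over $F$} has finite dimension over $F$. It is central only if we say so.
\item $K(R)$ is the connective $K$-theory spectrum of a ring $R$. We write $T^\wedge$ for the $p$-completion of a spectrum $T$ and $\LK T$ for its $K(1)$-localisation. The spectra $\THH$ and $\TC$ are always $p$-completed.
\item We write $T\leq n$ if $\pi_iT=0$ for $i>n$. This property is stable under limits, extensions, and filtered colimits. If $T/p\leq n$, then $T^\wedge\leq n$ and $\LK T=0$.
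\item $T_pM$ is the $p$-adic Tate module of an abelian group $M$.
\end{itemize}

\section{Known results and the invariant} \label{sec:recall}

\subsection{Higher local fields} \label{sec:local}

A \textit{$0$-local field} is a finite field. An \textit{$n$-local field}, or $n$-dimensional local field, is a complete discrete valuation field whose residue field is $(n-1)$-local. Such a field $F$ has finitely many roots of unity, and its finite extensions are again $n$-local. We have $\cd_p(F)=n+1$ if $\car(F)\neq p$, and $[F:F^p]=p^n$ if $\car(F)=p$.

\begin{thm}[Kato \cite{Kat1,Kat2}] \label{thm:kato}
For an $n$-local field $F$ there is an isomorphism $H^{n+1}(F)\cong\Qb_p/\Zb_p$. Under these isomorphisms, restriction to an extension of degree $d$ is multiplication by $d$. If $n=3$ and $\alpha$ is a Brauer class of order $p^r$, then $\alpha\cdot K_2(F)$ is the subgroup of order $p^r$ of $H^4(F)$.
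\end{thm}

The last assertion expresses the injectivity of the map from the Brauer group to the dual of $K_2(F)$. It is also stated in the introduction of \cite{Mats}.

\subsection{The invariant of Kahn and Levine} \label{sec:invariant}

Let $D$ be a central division algebra over a field $F$. We denote by $K^\et(D)$ the \'etale hypercohomology spectrum of $F$ with coefficients in $F'\mapsto K(D\otimes_FF')_{(p)}$, and we put
\[ C^\et(D)=\cofib\bigl(K(D)_{(p)}\to K^\et(D)\bigr). \]
Suppose $\cd_p(F)$ is finite. The homotopy groups of $C^\et(D)$ are torsion, because rational $K$-theory satisfies Galois descent. Extending scalars to $F_s$ gives a map $K_1^\et(D)\to F^\times_{(p)}$ which restricts to $\Nrd$ on $K_1(D)$. Call its kernel $\SK_1^\et(D)$. In every characteristic there is an edge map, functorial in $F$,
\begin{equation} \label{eq:edge}
\SK_1^\et(D)\to H^4(F)/[D]\cdot K_2(F).
\end{equation}

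\subsubsection{Characteristic different from $p$}
We may replace $F$ by its perfect closure. Kahn and Levine construct a spectral sequence converging to $K^\et_*(D)$ in which $H^j_\et(F,\Zb_{(p)}(q))$ contributes to degree $2q-j$ \cite[\S 6.9]{KL}. The terms of degree 1 are $F^\times_{(p)},0,H^4(F),H^6(F,\Qb_p/\Zb_p(4)),\ldots$ The only differential arriving at $H^4(F)$ comes from $K_2(F)_{(p)}$, and it is the product with $\pm[D]$ (loc.\ cit.). This gives \eqref{eq:edge}.

\subsubsection{Characteristic $p$}
We use the descent spectral sequence with terms $H^s(F,K_q(F_s)_{(p)})$. The group $K_q(F_s)$ has no $p$-torsion, and its quotient by $p^m$ is $W_m\Omega^q_{F_s,\log}$ \cite{GL,BK}. Hence for $q\geq1$ these terms are $K_q(F)_{(p)}$, $0$, and $H^{q+1}(F)$ for $s=0,1,2$, and they vanish for $s>2$. The spectral sequence is a module over $K_*(F)$, and $d_2(1)=\pm[D]$ \cite{Ant}. Again we get \eqref{eq:edge}.

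\subsubsection{Definition}
The $p$-part of $\sigma_D$ is the composite of $\SK_1(D)\to\SK_1^\et(D)$ with \eqref{eq:edge}. If $F$ is 3-local, there is no cohomology of degree at least 5. The spectral sequences then give the following.

\begin{lemma} \label{lem:etale}
If $F$ is $3$-local, then \eqref{eq:edge} is an isomorphism. Moreover $\pi_1C^\et(F)=H^4(F)$ and $\pi_2C^\et(F)=0$.
\end{lemma}

Write $D=D_p\otimes D'$, where $D_p$ is the $p$-primary component. The map $K(D_p)\to K(D)$ is a $p$-local equivalence over every extension of $F$, and over $F_s$ it is multiplication by the unit $\deg(D')$. So Theorem \ref{thm:main} can be proved one primary component at a time. \textit{From now on, the index of every division algebra is a power of $p$.} Then $\SK_1(D)$ is a $p$-group of finite exponent \cite[\S 23]{Dra}.

\subsection{The $p$-adic comparison} \label{sec:padic}

For a division algebra $D$ over $F$ we put
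\[ E(D)=\begin{cases}\LK K(D)&\text{if }\car(F)\neq p,\\ \TC(D)&\text{if }\car(F)=p,\end{cases}
\qquad C(D)=\cofib\bigl(K(D)^\wedge\to E(D)\bigr). \]
Let $F$ be $n$-local. The theory $E$ satisfies \'etale hyperdescent, and $K(F_s)^\wedge$ is the connective cover of $E(F_s)$ \cite{CM,GH}. So $C^\et(D)^\wedge\to C(D)$ is an isomorphism on $\pi_i$ for $i\geq1$.

\begin{lemma} \label{lem:k2}
Let $D$ be a division algebra over an $n$-local field, with $n\leq2$. Then the boundary map $\pi_2C(D)\to\pi_1K(D)^\wedge$ is injective, and its image lies in $\SK_1(D)$.
\end{lemma}

\begin{proof}
Let $F$ be the centre of $D$. As $F$ has finitely many roots of unity, $\SK_1(D)$ is the kernel of $\pi_1K(D)^\wedge\to\Nrd(D^\times)^\wedge$. Let $L$ be a finite splitting field. The kernel of $\Nrd(D^\times)^\wedge\to(L^\times)^\wedge$ is torsion by a norm argument. So it consists of roots of unity, and it is trivial. Since $(L^\times)^\wedge$ injects into $\pi_1E(L)$, the second assertion follows.

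It remains to prove that $\pi_2K(D)^\wedge\to\pi_2E(D)$ is surjective, and we can check this modulo $p$. By descent, $\pi_2E(D)$ is $H^2(F,\Zb_p(2))$ if $\car(F)\neq p$, and $\lim_mH^0(F,W_m\Omega^2_{\log})$ otherwise. Modulo $p$ both groups are $K_2(F)/p$. The transfer $K_2(M)\cong K_2(D_M)\to K_2(D)$ from a finite splitting field $M$ induces the norm on them. (In characteristic $p$ one checks this over $F_s$.) So it suffices to show that such norms generate $K_2(F)/p$. We can assume $n\geq1$.

Let $\car(F)=p$. If $n=1$, then $K_2(F)/p=0$. If $n=2$, put $q=\deg(D)$. The field $M=F^{1/q}$ splits $D$ and has degree $q^2$. Since $K_2(F)$ has no $p$-torsion, we get $N_{M/F}\{a^{1/q},b^{1/q}\}=\{a,b\}$.

Let $\car(F)\neq p$. The group $K_2(F)$ is generated by symbols $\{a,\pi\}$ with $\pi$ a uniformiser. Put $\pi_j=-(-\pi)^{1/p^j}$ and $F_j=F(\pi_j)$, so that $N_{F_j/F}(\pi_j)=\pi$. By Theorem \ref{thm:kato}, the union of the $F_j$ has $\cd_p\leq2$. The reduced norm of $D$ is therefore surjective over this union \cite[Thm.~24.8]{Sus1}. So for large $j$ we have $a=N_{M/F_j}(b)$ for a splitting field $M$, and $\{a,\pi\}=N_{M/F}\{b,\pi_j\}$.
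\end{proof}

\section{Maximal orders and cyclic homology} \label{sec:tc}

In this section, $F$ is any complete discrete valuation field whose residue field $k$ has characteristic $p$ and satisfies $[k:k^p]=p^e<\infty$. Let $D$ be a division algebra over $F$. We denote its valuation ring by $B$, the maximal ideal by $\mf=\Pi B$, and the residue algebra by $\Dbar$. Following \cite{HM,HLL}, we consider the cofibre of the transfer
\[ \TC(B|D)=\cofib\bigl(\TC(\Dbar)\to\TC(B)\bigr). \]

\begin{thm} \label{thm:tc}
The cofibre of the natural map
\[ \TC(B|D)\to\begin{cases}\LK\TC(B|D)&\text{if }\car(F)=0,\\ \TC(D)&\text{if }\car(F)=p\end{cases} \]
has no homotopy in degrees $\geq e$.
\end{thm}

As in \cite{Mat,HaW}, we deduce this Lichtenbaum--Quillen bound from a form of the Segal conjecture. To keep control of the degrees, we filter all of $D$, and not only $B$, by the valuation.

\subsection{The valuation filtration}

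\subsubsection{Filtered rings}
A filtered spectrum is a tower $\cdots\to Y^{i+1}\to Y^i\to\cdots$ indexed by $\Zb$. It is \textit{complete} if its limit is zero. The $\THH$ of a filtered ring is a filtered spectrum $Y^\bullet$ with $S^1$-action, and its associated graded is the $\THH$ of the associated graded ring. The Frobenius refines to maps
\[ \varphi:Y^i\to(Y^{pi})^{tC_p}, \]
so that $Y^0$ is a cyclotomic spectrum. We refer to \cite{Bru} and \cite[\S 3 \& App.~A]{AMMN}; the construction is the same for filtrations indexed by $\Zb$ as for non-negative ones. It extends to categories enriched in filtered spectra. It is Morita invariant and sends localisation sequences to cofibre sequences \cite{HSS}.

We apply this to the ring $D$ with the filtration $(\mf^i)_{i\in\Zb}$, and call the result $Y^\bullet=Y^\bullet(D)$. All $Y^i$ are connective. The first lemma is an analogue of Rognes' description of logarithmic $\THH$ \cite{Rog}.

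\begin{lemma} \label{lem:zero}
The filtration $Y^\bullet$ is complete, and $\TC(Y^0)=\TC(B|D)$.
\end{lemma}

\begin{proof}
Give $B$ and $\Dbar$ the induced filtrations. The filtered $B$-module $P=\Dbar$ is the cone of multiplication by $\Pi$ from a shift of $B$ to $B$. The filtered ring $D$ is the localisation of $B$ killing $P$ and its shifts. So we have a cofibre sequence of filtered spectra, compatible with Frobenius,
\[ \THH(\End P)^\bullet\to\THH(B)^\bullet\to Y^\bullet. \]
The derived endomorphism ring has $(\End P)^i=\fib(P^i\to P^{i+1})$. This is zero for $i>0$ and $\Dbar$ for $i=0$. Hence $\THH(\End P)^i$ is zero for $i>0$ and $\THH(\Dbar)$ for $i=0$. So $Y^0$ is the cofibre of the transfer $\THH(\Dbar)\to\THH(B)$, and $Y^i=\THH(B)^i$ for $i>0$.

Next we claim that
\begin{equation} \label{eq:cont}
\THH(B)\simeq\lim_j\THH(B/\mf^j).
\end{equation}
For the valuation ring $\Ocal$ of $F$, with uniformiser $\pi$, this is proved in \cite{DM}. We have $\THH(B/\pi^j)=\THH(B)\otimes_{\THH(\Ocal)}\THH(\Ocal/\pi^j)$. The module $\THH(B)$ has finitely many cells in each degree, because its base change to $\Ocal$ is the Hochschild complex of $B$ over $\Ocal$. The claim follows.

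The map $\THH(B)^\bullet\to\THH(B/\mf^j)^\bullet$ is an equivalence on $\gr^i$ for $i<j$. Its target is complete, since the connectivity of the $i$-th step tends to infinity with $i$. So the right side of \eqref{eq:cont} is the completion of $\THH(B)^\bullet$, and $Y^\bullet$ is complete.
\end{proof}

\subsubsection{The graded pieces}
The graded ring of $D$ is an Azumaya algebra over its own centre, however wild $D$ may be. That centre can be inseparable over the graded ring of $F$, but this does not change its $p$-rank.

\begin{lemma} \label{lem:segal}
We have $(\gr^jY)^{tC_p}=0$ if $p\nmid j$. For every $i\in\Zb$, the cofibres of
\[ \varphi:\gr^iY\to(\gr^{pi}Y)^{tC_p}\quad\text{and}\quad\varphi:Y^i\to(Y^{pi})^{tC_p} \]
are $\leq e-1$.
\end{lemma}

\begin{proof}
We have $\gr D=\Dbar[t^{\pm1};\theta]$, where $\theta$ is induced by conjugation by $\Pi$. Let $m$ be the order of $\theta$ on the centre of $\Dbar$, and let $\ell_0$ be the fixed field. By Skolem--Noether and Hilbert 90, the centre of $\gr D$ is $\ell_0[s^{\pm1}]$ with $s$ of weight $m$. Choose a finite Galois extension $\ell/\ell_0$ which contains the centre of $\Dbar$ and splits $\Dbar$. Then $\gr D\otimes_{\ell_0}\ell$ is a graded matrix algebra over $\ell[s^{\pm1}]$. Both $\THH$ and $\THH^{tC_p}$ satisfy descent along $\ell/\ell_0$, by \'etale base change and induction on the Postnikov tower (as in \cite[Cor.~3.4]{BMS}). So for the graded statements we may replace $\gr D$ by $\ell[s^{\pm1}]$.

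Since $[\ell:\ell^p]=p^e$, the module $\Omega^1_\ell$ has rank $e$. We have $\pi_*\THH(\ell)=\Omega^*_\ell[u]$ with $u$ of degree 2, and by the Cartier isomorphism $\varphi$ identifies $\THH(\ell)^{tC_p}$ with $\THH(\ell)[u^{-1}]$ (\cite[Cor.~8.18]{BMS}, \cite{Mat}). So the cofibre of $\varphi$ on $\THH(\ell)$ is $\leq e-2$. Now
\[ \THH(\ell[s^{\pm1}])=\bigoplus_{j\in\Zb}\THH(\ell)\otimes S^1(j)_+, \]
where $S^1(j)$ is the circle with the $j$-th power action and has weight $jm$. The Tate construction of the $j$-th summand vanishes if $p\nmid j$. The Frobenius maps the $j$-th summand to the Tate construction of the $pj$-th one by $\varphi\otimes\mathrm{id}$. The circle adds one degree, and the graded statements follow.

The Tate construction commutes with limits of towers of connective spectra. So the statement for $Y^i$ follows from completeness.
\end{proof}

\subsection{Adding poles}

Put $T^-_i=(Y^i)^{hS^1}$ and $T_i=((Y^i)^{tC_p})^{hS^1}$. We have maps $\varphi:T_i^-\to T_{pi}$ and $\can:T_i^-\to T_i$. For $i\leq0$ we can compose the second one with $T_i\to T_{pi}$, and we define
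\[ \Theta_i=\fib\bigl(\varphi-\can:T_i^-\to T_{pi}\bigr). \]
By \cite{NS} and Lemma \ref{lem:zero}, we have $\Theta_0=\TC(B|D)$. Let $T^-(D)$, $T(D)$, and $\Theta(D)$ be the colimits of these three towers as $i\to-\infty$.

\begin{prop} \label{prop:poles}
The cofibre of $\TC(B|D)\to\Theta(D)^\wedge$ is $\leq e-1$.
\end{prop}

\begin{proof}
For $i\leq-1$, the cofibre of $\Theta_{i+1}\to\Theta_i$ is the fibre of
\[ \varphi-\can:T^-_i/T^-_{i+1}\to T_{pi}/T_{pi+p}. \]
As $pi+1\leq i$ and $pi+p\leq i+1$, the map $\can$ factors through $T_{pi+1}/T_{pi+p}$. This spectrum is zero by Lemma \ref{lem:segal}. So we are left with the fibre of $\varphi$ on $(\gr^iY)^{hS^1}$, which is $\leq e-2$ by the same lemma. Hence $\Theta(D)/\Theta_0\leq e-2$. Modulo $p$ this gives the bound $e-1$.
\end{proof}

It remains to identify $\Theta(D)^\wedge$ with the target in Theorem \ref{thm:tc}.

\subsubsection{Equal characteristic}
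Let $\car(F)=p$. Then all $Y^i$ are modules over $\THH(\Fb_p)$, and $\colim Y^i=\THH(D)$. The class $u$ acts invertibly on the Tate constructions. So Lemma \ref{lem:segal} gives $(Y^{pi})^{tC_p}=Y^i[u^{-1}]$. The descent argument in its proof also gives $\THH(D)^{tC_p}=\THH(D)[u^{-1}]$. Hence the $C_p$-Tate construction commutes with our colimit. Since $T_i/p=(Y^i)^{tC_p}$ \cite[Lem.~IV.4.12]{NS}, we get $T(D)/p=\THH(D)^{tS^1}/p$.

The cofibres of $\varphi$ on the $Y^i$ are uniformly bounded above, so their homotopy fixed points also commute with the colimit. It follows that $T^-(D)/p=\THH(D)^{hS^1}/p$. Thus $\Theta(D)^\wedge=\TC(D)$, and Theorem \ref{thm:tc} holds in this case.

\subsubsection{Mixed characteristic}
Let $\car(F)=0$. By Proposition \ref{prop:poles}, the map $\TC(B|D)\to\Theta(D)^\wedge$ is a $K(1)$-equivalence. So the next lemma finishes the proof of Theorem \ref{thm:tc}. We use that $E(1)$-localisation $L_1$ is smashing, and that $T^\wedge$ is $K(1)$-local if $T/p$ is $L_1$-local.

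\begin{lemma}
If $\car(F)=0$, then $T^-(D)/p$ and $T(D)/p$ are $L_1$-local.
\end{lemma}

\begin{proof}
\textit{Reduction to one field.} Both $T^-(D)$ and $T(D)$ are modules over the ring $T^-(\Qb_p)$. (Rescaling the valuation of $\Qb_p$ only reindexes the filtration.) So it suffices to treat $T^-(\Qb_p)/p$.

Put $F_0=\Qb_p(\zeta_p)$ if $p$ is odd, and $F_0=\Qb_2(\zeta_3)$ if $p=2$. Then $Y^\bullet(\Qb_p)$ is an equivariant retract of $Y^\bullet(F_0)$. Indeed, for odd $p$ it is the summand of Galois invariants, as one sees on graded pieces. For $p=2$ we have $Y^\bullet(F_0)=Y^\bullet(\Qb_2)\otimes\Sb'$, where $\Sb'$ is the factor of rank two of the group ring $\Sb_{(2)}[C_3]$. So we may take $D=F_0$.

The ring $\colim Y^i$ is an $F_0$-algebra, and $\varphi$ maps it to the ring $\colim\,(Y^i)^{tC_p}$. So both vanish modulo $p$. The cofibres of $\varphi$ are uniformly bounded above, and hence $\varphi:T^-(F_0)/p\to T(F_0)/p$ is an equivalence. We prove that $T(F_0)/p$ is Bott periodic.

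\textit{The Bott map.} Let $\Ocal_0$ be the valuation ring of $F_0$ and $\Fb_q$ its residue field. The element $z=\zeta_p-1$ is a uniformiser. Since $K(\Fb_q)/p=\Zb/p$, the Bott element lies in the relative group, $\beta\in\pi_2(K(\Ocal_0,z)/p)$. Its Bockstein is $\zeta_p=1+z$. We have $p\beta=0$. For odd $p$ this is automatic. For $p=2$, the class $2\beta$ is the image of $\{-1,-1\}$, which is divisible by 2 because $-1=\zeta_3^2+\zeta_3^4$ is a sum of two squares. So $\beta$ extends to a map of $K(\Ocal_0)$-modules
\[ b:\Sigma^2K(\Ocal_0)/p\to K(\Ocal_0,z)/p. \]
The trace followed by $\varphi$ maps $K(\Ocal_0)$ to $T_0$, and it maps $K(\Ocal_0,z)$ through $T_1^-$ to the step of index $p$ of the tower $T_\bullet$. So $b$ induces maps $\Sigma^2T_i/p\to T_{i+p}/p$. We claim that they are equivalences. By completeness, we can check this on the graded ring $\Lambda=\gr T_\bullet/p$.

By the proof of Lemma \ref{lem:segal},
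\[ \pi_*\Lambda\cong\Fb_q[z^{\pm1},u^{\pm1}]\otimes\textstyle\bigwedge(\dlog z). \]
So non-zero homogeneous classes of even degree are units, and products of two classes of odd degree vanish. The class $\dlog z$ lifts to $\gr T_\bullet$. The image of $\beta$ in $\pi_2(\gr^1T^-_\bullet/p)$ is not zero, because the trace of its Bockstein $1+z$ has leading term $dz$. By Lemma \ref{lem:segal} with $e=0$, the Frobenius is injective on this group. Hence $\beta$ defines a unit $\bar\beta\in\pi_2\Lambda$.

The self-map of $\Lambda$ induced by $b$ and multiplication by $\bar\beta$ are both linear over $\gr T_\bullet$, and they agree on the unit. So their difference is $x\mapsto c\cdot\partial x$, where $\partial$ is the Bockstein and $c\in\pi_3\Lambda$. This vanishes for even $x$, as $c$ and $\partial x$ are odd. By linearity it vanishes on the multiples of $\dlog z$ as well. This proves the claim.

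\textit{Conclusion.} We get
\[ T(F_0)/p=T(F_0)\otimes_{K(\Ocal_0)}(K(\Ocal_0)/p)[b^{-1}]. \]
By the Lichtenbaum--Quillen theorem for $F_0$ (see \cite{CM}), the fibre of $K(\Ocal_0)/p\to L_1K(\Ocal_0)/p$ is bounded above. It dies when $b$ is inverted. So $(K(\Ocal_0)/p)[b^{-1}]$ is $L_1$-local, and so is $T(F_0)/p$.
\end{proof}

\section{A residue sequence} \label{sec:residue}

Let now $F$ be an $n$-local field with $n\geq1$, with valuation ring $\Ocal$, uniformiser $\pi$, and residue field $k$. For a division algebra $D$ over $F$ we keep the notations $B$, $\mf$, $\Dbar$, and $\theta$. We speak of the \textit{moderate case} if $\car(k)\neq p$ and of the \textit{wild case} if $\car(k)=p$. In the wild case $e=n-1$.

\subsection{Continuous $K$-theory}

By localisation, $K(D)$ is the cofibre of the transfer $K(\Dbar)\to K(B)$. We put
\[ K^c(B)=\lim_jK(B/\mf^j)\quad\text{and}\quad K^c(D)=\cofib\bigl(K(\Dbar)\to K^c(B)\bigr)^\wedge. \]
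In degree 1, nothing of interest is lost by passing to $K^c(D)$.

\begin{lemma} \label{lem:cont}
The fibre of $K(D)^\wedge\to K^c(D)$ has no homotopy in degrees $\leq0$. The map $\SK_1(D)\to\pi_1K^c(D)$ is injective.
\end{lemma}

\begin{proof}
The fibre is the completion of $\lim_jK(B,\mf^j)$. Each $K(B,\mf^j)$ is connected, and its $\pi_1$ is a quotient of $1+\mf^j$. Every product $u_ju_{j+1}\cdots$ with $u_i\in1+\mf^i$ converges, so $\lim^1$ of these groups vanishes. This proves the first assertion.

For the second one, we may assume that $D$ is central. Let $g_1,\ldots,g_r$ be a basis of $D$. The differential at the identity of $(a_i)\mapsto\prod_i[g_i,a_i]$ has image $[D,D]=\ker(\Trd)$. By the implicit function theorem, $[D^\times,D^\times]$ is open in $\SL_1(D)$. In the same way, $\Nrd$ is an open map.

Let $U_j$ be the image of $1+\mf^j$ in $K_1(D)$, and let $G$ be the image of $B^\times$. The group $\pi_1\cofib(K(\Dbar)\to K(B/\mf^j))$ is an extension of $\Zb$ by $G/U_j$. Suppose that $x\in\SK_1(D)$ dies in $\pi_1K^c(D)$. Then $x\in G^{p^m}U_j$ for all $m$ and $j$. Fix $m$ such that $p^m$ kills the $p$-primary torsion of $K_1(D)$, and write $x=y^{p^m}u$ with $u\in U_j$. For large $j$, the element $\Nrd(y)^{p^m}$ is close to 1, so $\Nrd(y)$ is close to a $p^m$-th root of unity of $F$. After multiplying $y$ by an element close to 1, we can assume that $\Nrd(y)$ is this root of unity. Then $y$ is $p$-primary torsion in $K_1(D)$, and $y^{p^m}=1$. So $x$ is represented by elements of $\SL_1(D)$ arbitrarily close to 1, and $x=1$.
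\end{proof}

\begin{lemma} \label{lem:target}
In the moderate case, $E(D)=\LK K^c(D)$. In the wild case, $E(D)$ is the target of the map in Theorem \ref{thm:tc}.
\end{lemma}

\begin{proof}
If $\car(F)=p$, there is nothing to prove. Otherwise, for an $\Ocal$-order $R$, put
\[ N(R)=\LK\fib\bigl(K(R,\pi R)\to\TC(R,\pi R)\bigr). \]
The fibre of the cyclotomic trace is nil-invariant and satisfies excision \cite{McC,LT}. So $N(R)$ does not change if $R$ is replaced by a larger order in the same algebra. It vanishes for matrix rings over complete discrete valuation rings, by the rigidity theorem of \cite{CMM}. Let $L$ be a finite separable extension of $F$ over which $D$ becomes a product of matrix algebras. Then $N(B\otimes\Ocal_L^{\otimes j})=0$ for all $j\geq1$, the tensor products being over $\Ocal$. Additive invariants satisfy finite flat descent after $K(1)$-localisation \cite{CMNN}, so $N(B)=0$.

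In the moderate case, $\TC(B)=0$ and $K^c(B)^\wedge=K(\Dbar)^\wedge$. So $N(B)=0$ says that $K(B)\to K^c(B)$ is a $K(1)$-equivalence. In the wild case, $K$ and $\TC$ of $\Fb_p$-algebras are $K(1)$-acyclic. We get $E(D)=\LK K(B)=\LK\TC(B)=\LK\TC(B|D)$.
\end{proof}

In the wild case, the trace maps $K^c(D)$ to $\TC(B|D)$ by \eqref{eq:cont}. So in both cases $K(D)^\wedge\to E(D)$ factors through $K^c(D)$. We put
\[ C^c(D)=\cofib\bigl(K^c(D)\to E(D)\bigr). \]
Lemma \ref{lem:cont} shows that
\begin{equation} \label{eq:compare}
\pi_iC(D)\to\pi_iC^c(D)\ \text{ is bijective for $i\leq1$ and surjective for $i=2$.}
\end{equation}

\subsection{The sequence}

\begin{prop} \label{prop:residue}
For $i\geq n-1$ there is an exact sequence
\[ \pi_iC(\Dbar)\to\pi_iC^c(D)\xrightarrow{\ \partial\ }\pi_{i-1}C(\Dbar)\xrightarrow{1-\theta_*}\pi_{i-1}C(\Dbar). \]
The map $\partial$ commutes with restriction of scalars from $D$ to $F$ and from $\Dbar$ to $k$.
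\end{prop}

\begin{proof}
The transfer from $\Dbar$ to $B$, followed by reduction to $\Dbar$, is given by the complex of bimodules $\Dbar\otimes^L_B\Dbar$. Its homology is $\Dbar$ in degree 0 and $\mf/\mf^2$ in degree 1. So it induces $1-\theta_*$ on additive invariants, where $\theta_*$ is the action of the invertible bimodule $\mf/\mf^2$.

In the moderate case, Lemma \ref{lem:target} now gives
\[ C^c(D)=\cofib\bigl(1-\theta_*:C(\Dbar)\to C(\Dbar)\bigr). \]
In the wild case, McCarthy's theorem \cite{McC} and \eqref{eq:cont} identify the cofibre of $K^c(B)^\wedge\to\TC(B)$ with $C(\Dbar)$. Hence the cofibre of $1-\theta_*$ is the cofibre of $K^c(D)\to\TC(B|D)$. By Theorem \ref{thm:tc} and Lemma \ref{lem:target}, it has the same homotopy groups as $C^c(D)$ in degrees $\geq e=n-1$.

Finally, $B$ is free of finite rank over $\Ocal$, and the ideals $\pi^jB$ are cofinal among the powers of $\mf$. So restriction of scalars maps the cofibre sequences defining $K^c(D)$ and $\TC(B|D)$ to those defining $K^c(F)$ and $\TC(\Ocal|F)$.
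\end{proof}

\section{Computing $\SK_1$} \label{sec:comp}

\subsection{Induction on the dimension}

We follow the top homotopy group of $C(D)$ up the tower of residue fields.

\begin{prop} \label{prop:top}
Let $D$ be a division algebra over an $n$-local field $F$, with $0\leq n\leq3$. Write $C'=C$ if $n\leq2$, and $C'=C^c$ if $n=3$.
\begin{enumerate}[\rm(i)]
\item The group $\pi_{n-1}C'(D)$ is isomorphic to $\Zb_p$, and restriction of scalars $\pi_{n-1}C'(D)\to\pi_{n-1}C'(F)$ is bijective.
\item We have $\pi_iC(D)=0$ for $n\leq i\leq2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n=0$. Then $D$ is a finite field, and $K(D)^\wedge$ is the connective cover of $E(D)$ by Quillen's computation. We have $\pi_{-1}E(D)=H^1(D,\Zb_p)\cong\Zb_p$. Restriction of scalars induces the corestriction on this group, which is bijective.

Let $n\geq1$, and apply the induction hypothesis to $\Dbar$ over $k$. The automorphism $\theta$ is $k$-linear, so $\theta_*$ does not affect restriction of scalars to $k$. By (i), it is therefore the identity on $\pi_{n-2}C(\Dbar)$. By (ii), we have $\pi_{n-1}C(\Dbar)=0$. So Proposition \ref{prop:residue} gives an isomorphism
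\[ \partial:\pi_{n-1}C^c(D)\to\pi_{n-2}C(\Dbar). \]
The same holds for $F$, and the two isomorphisms are compatible. Together with \eqref{eq:compare}, this proves (i).

For $n\leq i\leq2$, Proposition \ref{prop:residue} and the induction hypothesis give $\pi_iC^c(D)=0$. If $i\leq1$, we conclude by \eqref{eq:compare}. Let $i=2$. By Lemma \ref{lem:k2}, the boundary map embeds $\pi_2C(D)$ into $\SK_1(D)$. The image dies in $\pi_1K^c(D)$, because $\pi_2C^c(D)=0$. So it is zero by Lemma \ref{lem:cont}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $D$ be a central division algebra of $p$-power index over a 3-local field $F$. Put $H=H^4(F)/[D]\cdot K_2(F)$, and identify this group with $\SK_1^\et(D)$ by Lemma \ref{lem:etale}.

\subsubsection{Injectivity}
Let $x\in\ker(\sigma_D)$. Then $x$ dies in $K_1^\et(D)$, so it is the boundary of some $y\in\pi_2C^\et(D)$. The element $y$ is torsion, while $\pi_2C^c(D)\cong\Zb_p$ by Proposition \ref{prop:top}. Hence $y$ dies in $\pi_2C^c(D)$, and $x$ dies in $\pi_1K^c(D)$. By Lemma \ref{lem:cont}, $x$ is trivial.

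\subsubsection{The image}
Let $L\subset D$ be a separable maximal subfield. Since $D\otimes_FL\cong\End_L(D)$, restriction of scalars from $D$ to $L$ is base change to $L$ followed by Morita equivalence. So it induces the restriction map $H\to H^4(L)$.

Proposition \ref{prop:top}, applied to $D$ and to $L$ over $F$, shows that $\pi_2C^c(D)\to\pi_2C^c(L)$ is bijective. By Lemma \ref{lem:etale} and \S \ref{sec:padic}, we have $\pi_2C(L)=T_pH^4(L)\cong\Zb_p$. The surjection $\pi_2C(L)\to\pi_2C^c(L)\cong\Zb_p$ of \eqref{eq:compare} is thus an isomorphism. Using \eqref{eq:compare} for $D$, we find that $\pi_2C(D)\to\pi_2C(L)$ is surjective. This map factors through the quotient $T_p\,\pi_1C^\et(D)$ of $\pi_2C(D)$. So
\begin{equation} \label{eq:tate}
T_p\,\pi_1C^\et(D)\to T_pH^4(L)\ \text{ is surjective.}
\end{equation}

As $K_0(D)$ is torsion-free, $\pi_1C^\et(D)$ is the cokernel of $K_1(D)_{(p)}\to K_1^\et(D)$. It contains $J=H/\sigma_D(\SK_1(D))$, and the quotient embeds into $F^\times/\Nrd(D^\times)$, which has finite exponent. So $T_p\,\pi_1C^\et(D)=T_pJ$. Both $J$ and $H^4(L)$ are isomorphic to $\Qb_p/\Zb_p$. By \eqref{eq:tate}, the map $J\to H^4(L)$ is an isomorphism. In other words,
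\[ \sigma_D(\SK_1(D))=\ker\bigl(H\to H^4(L)\bigr). \]
Since $[L:F]=\ind(D)$, Theorem \ref{thm:kato} identifies this kernel with
\[ \tfrac{1}{\ind(D)}\Zb\big/\tfrac{1}{\per(D)}\Zb. \]
This gives the formula for $\SK_1(D)$.

\subsubsection{Exactness}
The field $F(X)$ splits $D$, so by functoriality the image of $\sigma_D$ dies in $H^4(F(X))$. Conversely, a class of $H$ which dies over $F(X)$ dies over $L(X)$. This field is purely transcendental over $L$, so the class dies over $L$. It therefore lies in the image of $\sigma_D$. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Consequences}

Let $F$ be a three-dimensional local field. The Tannaka--Artin problem over $F$ now has a numerical answer.

\begin{corr}
A central simple $F$-algebra has trivial $\SK_1$ if and only if its index equals its period. If $A$ is a division algebra and is a tensor product of two algebras of prime degree $p$, then $\SK_1(A)\cong\Zb/p$.
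\end{corr}

\begin{rem}
Take $F=\Fb_p((x))((y))((z))$ and $A=[1,x)_p\otimes[z^{-1},y)_p$. For the rank two valuation with residue field $\Fb_p((x))$, the first factor is unramified and the second one is totally ramified. So $A$ is a division algebra, and $\SK_1(A)\cong\Zb/p$. This algebra is wildly ramified for the $z$-adic valuation.
\end{rem}

We end with the comparison problem of \cite{Wou}. The invariants considered there take values in groups which map naturally to $H^4(F,\Qb/\Zb(3))/[A]\cdot K_2(F)$.

\begin{corr} \label{cor:multiples}
Let $A$ be a central simple $F$-algebra. Every homomorphism
\[ \SK_1(A)\to H^4(F,\Qb/\Zb(3))/[A]\cdot K_2(F) \]
is an integer multiple of $\sigma_A$. Moreover, the invariant $\per(A)\,\sigma_A$, which has values in $H^4(F,\Qb/\Zb(3))$ itself, is injective.
\end{corr}

\begin{proof}
By Theorem \ref{thm:kato}, multiplication by $\per(A)$ identifies the target of $\sigma_A$ with $H^4(F,\Qb/\Zb(3))\cong\Qb/\Zb$. An injective character of a finite cyclic group generates the character group.
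\end{proof}

\end{document}
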